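\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}

\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\DD{\mathbb{D}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}\def\cV{\mathcal{V}}
\def\sA{\mathsf{A}}\def\sB{\mathsf{B}}\def\Db{\mathrm{D}^b}\def\hG{\widehat{\Gamma}}
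\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Contractibility of stability manifolds of singular K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bridgeland conjectured that the stability manifold of a K3 surface is the universal cover of an explicit period domain.
We prove that, for a projective K3 surface with arbitrary rational double points and of arbitrary Picard rank, every connected component of the stability manifold is contractible.
It follows that the period domain is aspherical and that its fundamental group acts faithfully on the derived category.
The key input is a Lagrangian property of filtered modules over an ADE configuration of spherical objects.
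\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Mukai, sheaves on a K3 surface have been studied through the symmetries of its derived category.
The simplest non-trivial one is the spherical twist by the structure sheaf, which up to a shift sends $F$ to the fiber of $\mathrm{R}\Gamma(F)\otimes\mathcal{O}\to F$.
This is the syzygy construction.
Fantechi--Mir\'o-Roig \cite{FMR25} used syzygies to produce Lagrangians in moduli spaces of sheaves, and Lampetti--Morstabilini \cite{LM26} extended their construction to singular Calabi--Yau schemes.
Syzygies can be iterated, and taken with respect to other spherical objects, so one would like to know which relations these operations satisfy.
\medskip

For a smooth K3 surface, Bridgeland \cite{Bri08} proposed an answer.
He showed that a component of the stability manifold covers a period domain, with the cohomologically trivial autoequivalences preserving it as deck transformations.
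He conjectured that this component is simply connected and preserved by all autoequivalences.
Bayer--Bridgeland \cite{BB17} proved the conjecture in Picard rank one.
Very recently, Fan--Lee--Li \cite{FLL26} reduced contractibility in higher rank to a convexity property of masses, and announced a proof of that property.
\medskip

The goal of this paper is to treat \emph{singular} K3 surfaces.
Let $X$ be a complex projective K3 surface with rational double points and $g\colon Y\to X$ its minimal resolution.
Stability conditions on $\Db(X)$ exist \cite{Lan24,RV26}, and Chou \cite{Cho26} realized all of them as limits of stability conditions on $Y$.
If $X$ is singular, then $\Db(X)$ is not proper and has no Serre functor, so it lies outside the setting of \cite{BB17,FLL26}.

Let $N(X)$ be the image of the algebraic Mukai lattice $N(Y)$ under the orthogonal projection away from the exceptional curves.
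Let $\Delta(X)\subset N(X)$ be the set of non-zero projections of vectors of square $-2$.
We view central charges as vectors of $N(X)_\CC$.
Those whose real and imaginary parts span a positive plane, with the standard orientation, form an open set $\cP^+(X)$, and we put\[
\cP_0^+(X)\coloneqq\cP^+(X)\setminus\bigcup_{\delta\in\Delta(X)}\delta^\perp\ .
\]
We call the hyperplanes $\delta^\perp$ \emph{mirrors}, although in general they are not the mirrors of a reflection group.
Our main result is the following.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Let $X$ be a complex projective K3 surface with rational double points.
Then every connected component of $\Stab(X)$ is contractible, and the central charge exhibits it as the universal cover of $\cP_0^+(X)$.
\end{theorem}

There is no assumption on the Picard rank or on the types of the singular points.
For $X=Y$ this is the contractibility announced in \cite{FLL26}, for which we claim no priority.
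Our proof does not use that announcement.

Let $\Aut_0(Y)$ be the group of autoequivalences of $\Db(Y)$ acting trivially on $\mathrm{H}^*(Y,\ZZ)$.
Its elements preserving $\ker(g_*)$ descend to $\Db(X)$, and we denote by $\Aut_0(X)$ the group of autoequivalences obtained in this way.

\begin{theorem}[Theorem \ref{thm:aut}]\label{thm:B}
The space $\cP_0^+(X)$ is aspherical.
The group $\Aut_0(X)$ permutes the components of $\Stab(X)$ transitively, and the stabilizer of each component is isomorphic to $\pi_1(\cP_0^+(X))$.
\end{theorem}

We do not prove that $\Stab(X)$ is connected, which would be the other half of Bridgeland's conjecture.
\medskip

As in \cite{FLL26}, we start from the convexity of the mass of an object along geodesics of the period domain.
We use the mass as a Morse function.
The difficulty lies at the intersections of mirrors, where a subcategory of ADE type becomes massless.
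Infinitely many chambers meet at such a point, and one has to show that the directions in which the mass decreases form a connected set.

To do so, we encode directions by filtered modules over the massless category, and the derivative of the mass by a pairing which is subadditive in exact triangles.
An iterated extension of two directions then behaves like their sum.
The main point (Theorem \ref{thm:sum}) is that a well-chosen iterated extension is again a direction, up to a negligible direct summand.
This comes from a half-dimension statement (Lemma \ref{lem:lagrangian}), obtained by composing a Lagrangian with the Lagrangian correspondence of filtered objects.
The same kind of composition, which goes back to Brav--Dyckerhoff \cite{BD19}, underlies the syzygy Lagrangians of \cite{LM26}.

Completions of covers of mirror complements were introduced in this context by Allcock \cite{All13}, and convex functions on them appear in \cite{PP26}.
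Massless boundary strata are studied in \cite{BPPW22}.
The use of multiplicities of spherical objects as a height function is in the spirit of \cite{Ope26}.

\subsection{Linear overview}

In Section \ref{sec:stab}, we prove that $\Stab(X)$ covers $\cP_0^+(X)$ and describe it near an intersection of mirrors.

In Section \ref{sec:filtered}, we study filtered modules and prove Theorem \ref{thm:sum}.

In Section \ref{sec:main}, we compute the derivative of the mass and prove Theorem \ref{thm:A}.

In Section \ref{sec:aut}, we deduce Theorem \ref{thm:B}.

In Appendix \ref{app:morse}, we prove the Morse-theoretic lemma used in Section \ref{sec:main}.

\subsection*{Notations}
\begin{itemize}\itemsep=0.15cm
\item Triangulated categories are $\CC$-linear and carry their natural enhancements. We write $\hom$ for $\dim\Hom$, and functors are derived.
\item We put $\cK\coloneqq\ker(g_*)$, so that $\Db(X)\simeq\Db(Y)/\cK$. The heart $\cK^\heartsuit$ is the extension closure of the sheaves $\mathcal{O}_C(-1)$, for $C$ an exceptional curve.
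\item $\Stab(X)$ is the space of stability conditions on $\Db(X)$ with the support property with respect to $N(X)$. HN stands for Harder--Narasimhan, and $E_{>u}\to E$ is the part of $E$ of phases $>u$.
\item The \emph{heart at $\theta$} of a stability condition consists of the objects with phases in $(\theta,\theta+1]$. We put $Z^\theta\coloneqq\mathrm{Im}(e^{-i\pi\theta}Z)$.
\item An object $P$ is \emph{presilting} if $\Hom(P,P[n])=0$ for all $n>0$.
\end{itemize}

\section{Stability conditions on singular K3 surfaces}\label{sec:stab}

In this section we describe $\Stab(X)$ locally over $\cP^+(X)$.

\subsection{The covering property}

\begin{recollection}\label{rec:smooth}
By \cite[Theorem 1.1]{Bri08} and \cite[Theorem 1.3]{Ouc26}, the map $\Stab(Y)\to\cP_0^+(Y)$ is a covering and $\Aut_0(Y)$ acts simply transitively on its fibers.
Together with \cite[Theorem 6.8]{BM14}, this shows that for every stability condition on $Y$, every vector of square $-2$ is the class of a semistable object.
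\end{recollection}

\begin{recollection}[{\cite[Theorems 1.1, 1.3 and 1.4]{Cho26}}]\label{rec:chou}
Let $\sigma=(Z,\cA)\in\Stab(X)$.
\begin{enumerate}\itemsep=0.1cm
\item The objects $E\in\Db(Y)$ with $g_*E\in\cA$ and $\Hom(E,\cK^{\geq1})=0=\Hom(\cK^{\leq-1},E)$ form a bounded heart $\cB$. It contains $\cK^\heartsuit$ as a Serre subcategory, with quotient $\cA$.
\item The pairs $(\cK^{\leq0},(\cK^{\leq0})^\perp)$ and $({}^\perp(\cK^{\geq0}),\cK^{\geq0})$ are torsion pairs in $\Db(Y)$. In particular, every object of $\cB$ has a largest subobject and a largest quotient lying in $\cK^\heartsuit$.
\item There is a continuous family $\sigma_\epsilon=(Z_\epsilon,\cB)\in\Stab(Y)$ such that, as $\epsilon\to0$, we have $Z_\epsilon\to Z$ and the slicings converge uniformly to a slicing which $g_*$ maps into that of $\sigma$.
\end{enumerate}
\end{recollection}

Let $\cV\subset N(X)$ be the set of non-zero projections of vectors of $N(Y)$ of square $\geq-2$.

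\begin{lemma}\label{lem:classes}
Let $\sigma\in\Stab(X)$.
The class of every stable object lies in $\cV$.
Every $\delta\in\Delta(X)$ is the class of an object of mass at most $2|Z(\delta)|$.
\end{lemma}

\begin{proof}
By Recollection \ref{rec:chou}, a stable object of $\cA$ lifts to an object of $\cB$ with no non-zero subobject or quotient in $\cK^\heartsuit$.
This lift has only scalar endomorphisms, so its class has square $\geq-2$ by Serre duality.
For the second claim, lift $\delta$ to a vector of square $-2$ and represent it by a $\sigma_\epsilon$-semistable object $E$.
For small $\epsilon$, the phases of $g_*E$ lie in an arbitrarily short interval.
\end{proof}

\begin{definition}
Let $b\in\cP^+(X)$.
A class $v\in\cV$ is \emph{light} if $b(v)=0$, and \emph{heavy} otherwise.
We use the same words for stable objects.
\end{definition}

Let $\|\cdot\|$ be the Euclidean norm obtained by reversing the sign of the Mukai form on $\ker b$.
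For $v\in\cV$ we have $v^2\geq-2$, hence $\|v\|^2\leq2\|v_+\|^2+2$, where $v_+$ is the component of $v$ in the positive plane of $b$.
So there are finitely many light classes, and they are the elements of $\Delta(X)$ killed by $b$.
Moreover, there are a constant $C$ and a ball around $b$ on which
\begin{equation}\label{eq:support}
\|v\|\leq C|Z(v)|\qquad\text{for every heavy }v\ .
\end{equation}

\begin{proposition}\label{prop:covering}
The central charge defines a covering $\Stab(X)\to\cP_0^+(X)$.
\end{proposition}

\begin{proof}
Its image is open in $N(X)_\CC$, and lies in the closure of $\cP^+(Y)$ by Recollections \ref{rec:smooth} and \ref{rec:chou}.
As $N(X)$ is indefinite, the image lies in $\cP^+(X)$.
It avoids the mirrors by Lemma \ref{lem:classes}.
Near $b\in\cP_0^+(X)$, the same lemma and \eqref{eq:support} give the support property with a constant independent of the stability condition.
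The deformation theorem \cite{Bri07} then shows that a neighborhood of $b$ is evenly covered, as in \cite[Proposition 8.3]{Bri08}.
\end{proof}

\subsection{Masses}

We shall need to measure central charges with different norms.

\begin{definition}
For a finite measure $\nu$ on $\RR/\ZZ$, put $|z|_\nu\coloneqq\int|\mathrm{Im}(e^{-i\pi\theta}z)|\,d\nu(\theta)$.
If $E$ has HN factors $A_i$ with respect to $\sigma$, put
\[
m^\nu_\sigma(E)\coloneqq\sum_i|Z(A_i)|_\nu\ .
\]
We write $m^\theta$ when $\nu$ is the Dirac measure at $\theta$.
We call $\nu$ \emph{regular} if it has a positive continuous density; then $|\cdot|_\nu$ is a norm, of class $C^1$ away from $0$.
The usual mass $m$ corresponds to $\nu=\frac{\pi}{2}d\theta$.
\end{definition}

The function $m^\nu(E)$ is continuous.
For $\sigma'$ near $\sigma$, the HN filtration for $\sigma'$ refines the one for $\sigma$.
Hence
\begin{equation}\label{eq:minorant}
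m^\nu_{\sigma'}(E)\geq\sum_i|Z'(A_i)|_\nu\ ,\qquad\text{with equality at }\sigma'=\sigma\ .
\end{equation}
It follows that $m^\nu(E)$ is a locally convex function of the central charge.

\begin{definition}
Let $b\in\cP^+(X)$.
Choose a ball around $b$ on which \eqref{eq:support} holds, and so small that for some $m_0>0$ we have $|Z(v)|\geq m_0$ for heavy $v$ and $|Z(v)|<m_0/2$ for light $v$.
A \emph{sheet at $b$} is a connected component of the preimage of this ball in $\Stab(X)$.
A \emph{ray} is the lift to a sheet of a segment $t\mapsto b+tw$, $t>0$.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $\nu$ be regular and $p$ a sheet at $b$.
Then $m^\nu(E)$ has the same finite limit $m^\nu_p(E)$ along all rays of $p$, and this limit is a finite sum of numbers $|b(v)|_\nu$ with $v$ heavy.
Moreover, for $\sigma\in p$,
\[
m^\nu_\sigma(E)\geq e^{-C\|Z-b\|}\,m^\nu_{\sigma'}(E)
\]
whenever $\sigma'$ lies on the ray between $b$ and $\sigma$, and likewise with $m^\nu_p(E)$ on the right.
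The constant $C$ depends only on $b$ and $\nu$.
\end{lemma}

\begin{proof}
Let $\varphi(t)$ be the value of $m^\nu(E)$ along a ray with $\|w\|=1$, and $\varphi_0(t)$ the contribution of the light stable factors.
The function $\varphi$ is convex.
Where it is differentiable, its derivative is that of the right-hand side of \eqref{eq:minorant}, which is a sum over the stable factors.
By \eqref{eq:support},
\[
\varphi'(t)\geq\varphi_0(t)/t-C\varphi(t)\ .
\]
Thus $e^{Ct}\varphi(t)$ is non-decreasing, which gives the limit and the inequality.
Since $\varphi'$ is bounded above near $0$, we also get $\varphi_0(t)=O(t)$.
Only finitely many lists of heavy classes occur, so the limit has the stated form.
Finally, a convex function on an open convex cone has the same limit along all rays to the vertex \cite[Theorem 7.5]{Roc70}.
So the limit is a locally constant function of the ray.
\end{proof}

\subsection{The massless category}

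Fix a sheet $p$ at $b$.
Let $V\subset N(X)_\RR$ be the span of the light classes.
The objects $F$ with $m_p(F)=0$ form a thick subcategory $\cL\subset\Db(X)$, by the triangle inequality for the mass \cite[Proposition 3.3]{Ike21}.
Let $\cN\subset\Db(Y)$ be its preimage, so that $\cL\simeq\cN/\cK$.

\begin{proposition}\label{prop:local}\hfill
\begin{enumerate}\itemsep=0.1cm
\item For every $\sigma\in p$, the category $\cL$ consists of the objects whose stable factors are all light. In particular, $\sigma$ restricts to a stability condition on $\cL$.
\item Let $\cH$ be the heart at $\theta$ of this restriction, and let $\cB$ be the lift of the heart at $\theta$ of $\sigma$. Then $\cB\cap\cN$ is a finite length heart of $\cN$ with Serre quotient $\cH$. Its simple objects form an ADE configuration of spherical objects.
\item The restrictions lie in a contractible component $\Sigma$ of $\Stab(\cL)$, all of whose hearts arise as in (2) and have finitely many torsion classes. Restriction identifies $p$ with the set of $(x,\tau)\in V_\CC^\perp\times\Sigma$ such that $b+x+Z_\tau$ lies in the ball.
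\end{enumerate}
\end{proposition}

\begin{proof}
(1) An object of mass $<m_0$ has only light factors.
As long as an object has only light factors, its mass along a ray satisfies $\varphi'=\varphi/t$.
Hence a light stable object remains semistable, of the same phase, along the whole ray through $\sigma$.
In particular it lies in $\cL$.
Conversely, an object of $\cL$ has only light factors near $b$, hence along the whole ray.

(2) Only finitely many classes of stable objects occur in $\cL$, so $\cH$ has finite length.
By Recollection \ref{rec:chou}(2), so does $\cB\cap\cN$.
No non-trivial positive combination of the classes of its simple objects vanishes: apply $Z$, and then use that the exceptional curves are independent.
These classes have square $\geq-2$ and lie in the negative definite space $\ker b\subset N(Y)_\RR$, so the simple objects are spherical.
Distinct simple objects have non-negative Mukai pairing.
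Hence their classes are linearly independent, and they form an ADE diagram.

(3) The endomorphism algebra of the sum of the simple objects is formal \cite{Dav24}.
So $\cB\cap\cN$ is the category of finite-dimensional modules over a preprojective algebra of Dynkin type.
It has finitely many torsion classes \cite{Miz14}, and therefore so does $\cH$.

By Lemma \ref{lem:classes}, every light class $\delta$ is represented by an object of $\cL$ of mass at most $2|Z(\delta)|$.
Thus $K_0(\cL)_\RR=V$.
Let $\Sigma$ be the component containing the restrictions, and $p'\subset V_\CC^\perp\times\Sigma$ the set in the statement.
A path in $p'$ starting in the image of $p$ lifts to $p$ as long as its central charge avoids the mirrors.
It cannot reach a mirror, because the masses of non-zero objects are locally bounded below on $\Sigma$.
So $p\to p'$ is a surjective map between coverings of the same space.

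After rescaling, every heart of $\Sigma$ is therefore as in (2).
Qiu--Woolf \cite[Theorem A]{QW18} proved that a component is contractible if all its hearts have finite length, finitely many simple objects and finitely many torsion classes.
So $\Sigma$, and hence $p'$, is contractible, and $p\to p'$ is a homeomorphism.
\end{proof}

\section{Filtered modules over an ADE configuration}\label{sec:filtered}

We keep $\cK\subset\cN$ and $\Sigma$ as in Proposition \ref{prop:local}.
All that we need later from this section is Proposition \ref{prop:pairing}(4), Corollary \ref{coro:negative} and Lemma \ref{lem:tilting}.

\subsection{Duality}

\begin{recollection}\label{rec:modules}
Let $\cM$ be the category of pseudo-perfect modules over $\cN$, that is, modules whose values have finite-dimensional total cohomology.
It contains $\cN$, and we put $\cC\coloneqq\cM/\cN$.
Let $S_1,\dots,S_r$ be the simple objects of any heart as in Proposition \ref{prop:local}(2).
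Then $\cM$ is the category of dg modules with finite-dimensional cohomology over the zigzag algebra $\sA\coloneqq\mathrm{Ext}^*(\bigoplus S_i,\bigoplus S_i)$.
By Koszul duality, it is the perfect derived category of the derived preprojective algebra.
We use the following standard facts; see \cite{KN13} and \cite[Section 5]{IY18}.
\begin{enumerate}\itemsep=0.1cm
\item The category $\cM$ is Hom-finite and idempotent complete, and its mapping complexes are bounded above.
\item There are objects $P_1,\dots,P_r$ with presilting sum such that $\RHom(P_i,S_j)=\CC^{\delta_{ij}}$. Every $h\in\cM$ has a finite filtration whose successive graded pieces are $\bigoplus_iP_i[n]^{\hom(h,S_i[n])}$, with $n$ increasing.
\item The category $\cC$ is Hom-finite and Krull--Schmidt, and its indecomposable objects are the images of the $P_i$.
\item We have $K_0(\cN)_\QQ=K_0(\cM)_\QQ$. So the Euler form of $\cN$ extends to a rational form $\chi$ on $K_0(\cM)$, which is the usual Euler form when one argument lies in $\cN$.
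\end{enumerate}
We let $\cM_0\subset\cM$ be the thick subcategory of objects $h$ with $\RHom(h,\cK)=0$.
For such $h$, the functor $\Hom(h,-)$ descends to $\cL$.
\end{recollection}

\begin{recollection}[Tate duality]\label{rec:tate}
Let $\sB$ be an iterated extension of $\sA$-bimodules of the form $\Hom_\CC(h,h')$ with $h,h'\in\cM$.
Let $\Gamma(\sB)$ be its Hochschild cochain complex, and $\Gamma_c(\sB)$ its Hochschild chain complex shifted by $[-2]$.
Then $\Gamma_c(\sB)^*\simeq\Gamma(\sB^*)[2]$, so $\Gamma_c(\sB)$ is bounded below.
By Serre duality, $\sA$ is a graded symmetric Frobenius algebra.
Its Casimir element defines a natural map $\Gamma_c\to\Gamma$, whose cone we denote by $\hG$.
For $\sB=\Hom_\CC(h,h')$, this map is the composition
\[
\RHom(\sA,h')\otimes_\sA\RHom(h,\sA)\to\RHom(h,h')\ ,
\]
so that $\hG(\sB)=\RHom_\cC(h,h')$ by \cite{Dri04}.
Since the Casimir element is symmetric, the map $\Gamma_c\to\Gamma$ is self-dual up to sign.
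We obtain natural perfect pairings
\[
H^n\hG(\sB)\times H^{1-n}\hG(\sB^*)\to\CC\ ,
\]
for which the images of $H^n\Gamma(\sB)$ and $H^{1-n}\Gamma(\sB^*)$ are the annihilators of each other.
\end{recollection}

\begin{definition}
Let $\Fil(\cC)$ be the stable category of objects of $\cC$ with a decreasing filtration indexed by $\RR$ and having finitely many jumps.
The category of \emph{filtered modules} is
\[
\cF\coloneqq\cM\times_\cC\Fil(\cC)\ .
\]
Thus $F\in\cF$ is a module $h$ together with a filtration of its image in $\cC$.
We write $\gr^uF\in\cC$ for the graded pieces, and $(h,u)$ for the module $h$ with a single jump at $u$.
The \emph{twist} $F\langle n\rangle$ is obtained by shifting by $[n]$ and adding $n$ to all indices.
The shift $[n]$ alone does not change the indices.
\end{definition}

The category $\cF$ is Hom-finite and idempotent complete, hence Krull--Schmidt.
We have $\Fil(\cC)\simeq\Fil(\cM)/\Fil(\cN)$, so filtered objects and exact triangles lift to $\Fil(\cM)$.
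Given lifts of $F,G\in\cF$, the bimodule $\sB$ of linear maps between them is filtered, with maps from index $u$ to index $v$ placed at $v-u$.
Then
\begin{equation}\label{eq:hom}
\RHom_\cF(F,G)\simeq\Gamma(\sB)\times_{\hG(\sB)}\hG(\sB_{\geq0})\ .
\end{equation}
We call the map induced by a morphism on graded pieces its \emph{symbol}.

\begin{lemma}\label{lem:lagrangian}
For $F,G\in\cF$, the images of the symbol maps
\begin{align*}
\Hom(F,G)&\to\textstyle\bigoplus_u\Hom_\cC(\gr^uF,\gr^uG)\ ,\\
\Hom(G,F[1])&\to\textstyle\bigoplus_u\Hom_\cC(\gr^uG,\gr^uF[1])
\end{align*}
are the annihilators of each other.
\end{lemma}

\begin{proof}
Let $U\subset H^0\hG(\sB)$ be the image of $H^0\Gamma(\sB)$.
Let $R\subset H^0\hG(\sB)\oplus H^0\hG(\gr^0\sB)$ be the image of $H^0\hG(\sB_{\geq0})$.
By \eqref{eq:hom} and Mayer--Vietoris, the first image in the statement is the image of $U$ under the linear relation $R$.
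The second is described in the same way by $U'$ and $R'$, formed in degree $1$ from $\sB^*$.

We have $U^\perp=U'$ by Recollection \ref{rec:tate}.
The triangle $\sB_{\geq0}\to\sB\oplus\gr^0\sB\to\sB/\sB_{>0}$ shows that $R$ is the kernel of the map to $H^0\hG(\sB/\sB_{>0})$.
Since $(\sB/\sB_{>0})^*=(\sB^*)_{\geq0}$, we get $R^\perp=R'$, up to a sign on one factor.
We conclude because taking annihilators commutes with the composition of linear relations between finite-dimensional spaces.
\end{proof}

\subsection{A subadditive pairing}

\begin{construction}[Truncated Euler characteristics]
Keep the notation of \eqref{eq:hom}, and let $\sB_S$ be the subquotient of $\sB$ with indices in an interval $S$.
Put
\[
\chi^{\leq n}\Gamma(\sB_S)\coloneqq\sum_{v-u\in S}\chi(\gr^u\widetilde F,\gr^v\widetilde G)-\sum_{i>n}(-1)^i\dim H^i\Gamma(\sB_S)\ ,
\]
where $\widetilde F,\widetilde G$ are the chosen lifts.
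In very negative degrees, the complexes $\hG(\sB_S)$ and $\RHom_\cF(F,G)$ agree with $\Gamma(\sB_S)$ and $\Gamma(\sB_{\geq0})$ respectively.
This defines $\chi^{\leq n}$ for them when $n\ll0$, and we extend it to all $n$ by the rule $\chi^{\leq n}-\chi^{\leq n-1}=(-1)^n\dim H^n$.
The result does not depend on the lifts, because an object of $\Fil(\cN)$ contributes zero for $n\ll0$.

Let $A\to B\to C$ be a triangle of such complexes, induced by a triangle in one variable or by a subdivision of $S$.
The additivity of $\chi$ and the long exact sequence give
\begin{equation}\label{eq:additivity}
\chi^{\leq n}A+\chi^{\leq n}C-\chi^{\leq n}B=(-1)^n\rk(H^nC\to H^{n+1}A)\ .
\end{equation}
\end{construction}

\begin{definition}
For $F,G\in\cF$, put $R_k\coloneqq\RHom_\cF(F\langle k\rangle,G)$ and
\begin{align*}
I(F,G)&\coloneqq\sum_{k\in\ZZ}\big(\chi^{\leq0}R_k+\chi^{\leq0}R_{k+1}\big)\ ,\\
J(F,G)&\coloneqq I(F,G)-\sum_{u,v}\chi^{\leq-1}\RHom_\cC\big(\gr^uF[\lfloor v-u\rfloor],\gr^vG\big)\ .
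\end{align*}
Let $T$ be the sum of the indecomposable objects of $\cC$, so that $T\simeq T[1]$.
Put $\ell(F)\coloneqq\sum_u\hom_\cC(T,\gr^uF)$, and let $\ell_\theta(F)$ be the part of this sum with $u\in\theta+\ZZ$.
\end{definition}

The sum defining $I$ is finite.
Indeed, for $k\gg0$ the complex $R_k=\Gamma_c(\sB)[-k]$ lies in positive degrees and $\chi^{\leq0}R_k=0$.
For $k\ll0$ the complex $R_k=\Gamma(\sB)[-k]$ lies in negative degrees, and $\chi^{\leq0}R_k$ is $(-1)^k$ times a constant.
The functions $I$, $J$ and $\ell_\theta$ are additive on direct sums and invariant under twists.

\begin{proposition}\label{prop:pairing}\hfill
\begin{enumerate}\itemsep=0.1cm
\item The functions $I$, $J$ and $\ell_\theta$ are subadditive on exact triangles, in each variable. For a triangle $F'\to F\to F''$, we have
\[
J(F,G)\leq J(F',G)+J(F'',G)-2\rk\big(\Hom(F',G)\to\Hom(F'',G[1])\big)\ .
\]
\item We have $J\geq0$ and $I(F,G)\geq-C\ell(F)\ell(G)$, where $C$ depends only on $\cN$.
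\item For $P,Q\in\cM$, put $J(P,Q)\coloneqq J\big((P,u),(Q,u-\tfrac12)\big)$ and
\[
e(P,Q)\coloneqq\sum_{n\geq1}\big(\hom(P,Q[n])+\hom(Q,P[n])\big)\ .
\]
Then $J(P,Q)$ is an integer between $e(P,Q)/2$ and $e(P,Q)$.
\item Let $G$ have underlying module $h$. Let $h_1\to h\to h_2$ be a triangle in $\cM$ lifting the step $G_{\geq u}$ of the filtration. Assume that $\Hom(h_1,S_j[n])=0$ for $n<0$ and $\Hom(S_j[n],h_2)=0$ for $n\geq0$, for all $j$. Then
\[
\chi^{\leq0}\RHom_\cF((P_i,u),G)=\chi(P_i,h_1)\ .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:additivity}, $\chi^{\leq0}$ is subadditive with the indicated defect, and $\chi^{\leq-1}$ is superadditive.
The claim for $\ell_\theta$ is clear.

(2) There is a triangle $R_{k+1}[1]\to R_k\to D_k$, where $D_k\coloneqq\hG(\sB_{[k,k+1)})[-k]$.
Applying \eqref{eq:additivity} with $n=-1$, we find
\begin{multline}\label{eq:term}
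\chi^{\leq0}R_k+\chi^{\leq0}R_{k+1}\\
=\dim H^0R_k+\rk(H^{-1}D_k\to H^1R_{k+1})+\chi^{\leq-1}D_k\ .
\end{multline}
By superadditivity, $\sum_k\chi^{\leq-1}D_k$ is at least the sum subtracted in the definition of $J$.
Hence $J\geq0$.
That sum is bounded in absolute value by $C\ell(F)\ell(G)$, since $\cC$ has finitely many indecomposable objects.

(3) Here $R_k=\Gamma(\sB)[-k]$ for $k<0$, and $R_k=\Gamma_c(\sB)[-k]$ for $k\geq0$.
Only $D_{-1}$ is non-zero.
Since $H^n\Gamma_c(\sB)=\Hom(Q,P[2-n])^*$, formula \eqref{eq:term} gives
\[
J(P,Q)=e(P,Q)-\rk\big(\Hom(Q,P[1])^*\to\Hom(P,Q[1])\big)\ .
\]

(4) There is a triangle $\RHom(P_i,h_1)\to\RHom_\cF((P_i,u),G)\to\RHom(h_2,P_i)^*[-2]$.
By Recollection \ref{rec:modules}(2) and Serre duality, $h_1$ is built from the $P_j[n]$ with $n\geq0$, and $h_2$ from those with $n\leq1$.
So the first term lies in degrees $\leq0$ and the third in degrees $\geq1$.
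\end{proof}

\subsection{Sums of presilting objects}

We can now prove the main result of this section.
Fix $\theta<\theta'<\theta+1$.
We extend $I$, $J$ and $\ell$ linearly to formal combinations of objects with positive rational coefficients.

\begin{theorem}\label{thm:sum}
Let $F_0\in\cF$ have its underlying module in $\cM_0$ and its jumps in $\{\theta,\theta'\}+\ZZ$, and let $\epsilon>0$.
Then there is a formal combination $W=\sum_ty_t\,(P^t,u_t)$, with at most $2r$ terms, such that:
\begin{enumerate}\itemsep=0.1cm
\item $u_t\in\{\theta,\theta'\}$, and $P^t\in\cM_0$ is indecomposable with indecomposable image in $\cC$;
\item $\Hom(P^s,P^t[n])=0$ whenever $n-1+u_t\geq u_s$;
\item $\ell_\theta(W)\leq\ell_\theta(F_0)$ and $\ell_{\theta'}(W)\leq\ell_{\theta'}(F_0)$;
\item $J(W,G)\leq J(F_0,G)$ and $I(W,G)\leq I(F_0,G)+\epsilon\ell(G)$ for all $G\in\cF$.
\end{enumerate}
\end{theorem}

\begin{proof}
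Consider the smallest class of pairs $(F,d)$ which contains $(F_0,1)$ and is closed under two operations:
twisting a direct summand of $F$;
and passing from $(F',d')$, $(F'',d'')$ to $(F,d'+d'')$, for any triangle $F'\to F\to F''$.
For every such pair, the underlying module of $F$ lies in $\cM_0$.
By Proposition \ref{prop:pairing}(1), the values of $I(-,G)$, $J(-,G)$, $\ell_\theta$ and $\ell_{\theta'}$ on $F$ are at most $d$ times their values on $F_0$.
Fix a small $0<\eta<1$, and choose a pair for which the non-negative number
\[
\Phi(F,d)\coloneqq\ell(F)/d+J(F,F)/d^2
\]
is within $\eta$ of its infimum.
\smallskip

\emph{Step 1: self-extensions of $F$ have few symbols.}
Fix an isomorphism $T\simeq T[1]$.
The symbol of $y_n\in\Hom(F,F\langle n\rangle[1])$ then defines, and is determined by, an endomorphism $\bar y_n$ of the vector space $\bigoplus_u\Hom_\cC(T,\gr^uF)$.
This endomorphism lowers $u$ by $n$.
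Let $L$ be the space of finite sums $\sum_n\bar y_n$, and choose such a sum of maximal rank $\varrho$.

For large $q$, put $F_q\coloneqq\bigoplus_{k=1}^qF\langle k\rangle$.
Let $F'$ be the extension of $F_q$ by itself whose components are the $y_n\langle k\rangle$.
Its symbol is a block Toeplitz matrix, which differs from a block circulant matrix by a matrix of bounded rank.
The circulant is the direct sum of the matrices $\sum_n\zeta^n\bar y_n$ for $\zeta^q=1$.
These are all conjugate, by means of the grading.
So the symbol has rank $q\varrho+O(1)$, and
\[
\ell(F')=2q\ell(F)-2q\varrho+O(1)\ ,\qquad J(F',F')\leq4q^2J(F,F)\ .
\]
Therefore $\Phi(F',2qd)\leq\Phi(F,d)-\varrho/d+O(1/q)$, which forces $\varrho\leq\eta d$.
The space $L$ is tangent to the variety of matrices of rank $\varrho$, so
\[
\dim L\leq2\varrho\,\ell(F)\leq2\eta\,\ell(F_0)\,d^2\ .
\]

\emph{Step 2: $F$ almost splits.}
After twisting summands, write $F=\bigoplus_\alpha F_\alpha^{m_\alpha}$, with the $F_\alpha$ indecomposable and pairwise non-isomorphic up to twist.
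The graded algebra $\mathsf E\coloneqq\bigoplus_n\Hom(F\langle n\rangle,F)$ is finite-dimensional, with semisimple quotient $\prod_\alpha\Mat_{m_\alpha}$.
Taking symbols gives a homomorphism
\[
\mathsf E\to\prod_{u\in\{\theta,\theta'\}}\End_\cC\Big(\bigoplus_k\gr^{u+k}F[-k]\Big)\ .
\]
By Lemma \ref{lem:lagrangian}, its image has codimension $\dim L$.

Call a \emph{type} a pair $t$ consisting of $u\in\{\theta,\theta'\}$ and an indecomposable object of $\cC$.
Let $w_t$ be the multiplicity of that object in $\bigoplus_k\gr^{u+k}F[-k]$.
Let $w_{\alpha t}$ be the same number for $F_\alpha$, and put $w_\alpha\coloneqq\sum_tw_{\alpha t}$.
The semisimple quotient of the target above is $\prod_t\Mat_{w_t}$, and the image of $\mathsf E$ in it has codimension at most $\dim L$.

On the other hand, the $\mathsf E$-module $\CC^{w_t}$ has $w_{\alpha t}$ composition factors $\CC^{m_\alpha}$.
The radical of $\mathsf E$ acts by strictly block triangular matrices.
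So the image of $\mathsf E$ in $\prod_t\Mat_{w_t}$ has dimension at most
\[
\sum_{w_\alpha\geq1}m_\alpha^2+\frac12\sum_t\Big(w_t^2-\sum_\alpha w_{\alpha t}m_\alpha^2\Big)\leq\frac12\sum_tw_t^2+\frac12\sum_{w_\alpha=1}m_\alpha^2\ .
\]
Among the $F_\alpha$ with $w_\alpha=w_{\alpha t}=1$, let $F_t$ be one of largest multiplicity $m_t$.
If there is none, put $m_t=0$.
The last sum is at most $\sum_tm_tw_t$.
Comparing the two estimates, we get
\[
\sum_t(w_t-m_t)^2\leq\sum_tw_t(w_t-m_t)\leq2\dim L\leq4\eta\,\ell(F_0)\,d^2\ .
\]
We keep only the types with $m_t\geq\eta^{1/4}d$.
Then
\[
F=\bigoplus_tF_t^{m_t}\oplus F''\ ,\qquad\ell(F'')\leq C'\eta^{1/4}d\ ,
\]
where $C'$ is independent of $\eta$.
Each $F_t$ has a single jump, so after twisting $F_t=(P^t,u_t)$ as in (1).
\smallskip

\emph{Step 3: the $F_t$ have no extensions.}
Suppose that $0\neq y\in\Hom(F_s,F_t\langle k\rangle[1])$, and put $m\coloneqq\min(m_s,m_t)$.
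Let $F\langle k\rangle\to F'\to F$ be the extension given by $y^{\oplus m}$.
For $G=F\langle k\rangle$, the connecting map of Proposition \ref{prop:pairing}(1) has rank at least $m^2$.
Hence
\[
J(F',F')\leq2J(F',F)\leq4J(F,F)-4m^2\ .
\]
So $\Phi(F',2d)\leq\Phi(F,d)-\eta^{1/2}$, which is absurd.
If $u_t+k\geq u_s$, the group that we have just shown to vanish is $\Hom(P^s,P^t[k+1])$.
This proves (2).

Finally, put $y_t\coloneqq m_t/d$.
By Proposition \ref{prop:pairing}(2), discarding $F''$ does not increase $J(-,G)$, and increases $I(-,G)/d$ by at most $CC'\eta^{1/4}\ell(G)$.
This gives (3) and (4) for $\eta$ small.
\end{proof}

By clearing denominators, the theorem also applies when $F_0$ is a formal combination.

\begin{definition}
Fix $G\in\cF$.
For an indecomposable presilting object $P\in\cM_0$, put $c_u(P)\coloneqq I((P,u),G)$.
We call $P$ \emph{$u$-negative} if $c_u(P)<0$.
\end{definition}

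\begin{corollary}\label{coro:negative}\hfill
\begin{enumerate}\itemsep=0.1cm
\item Any two $\theta$-negative objects are joined by a finite sequence of $\theta$-negative objects in which consecutive terms have presilting sum.
\item Suppose that there exist both $\theta$-negative and $\theta'$-negative objects. Then there are a $\theta$-negative $P$ and a $\theta'$-negative $Q$ such that $\Hom(P,Q[n])=0$ for $n>0$ and $\Hom(Q,P[n])=0$ for $n>1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We place all objects at index $\theta$.
Let $P,P'$ satisfy $c_\theta(P),c_\theta(P')<-2\eta<0$, and let $s>0$ be a small rational number.
Put $W_0\coloneqq P$, and obtain $W_{n+1}$ by applying Theorem \ref{thm:sum} to $(1-s)W_n+sP'$.
We choose the errors in the values of $I(-,G)$ to have sum less than $\eta$.
Then $I(W_n,G)<-\eta$ for all $n$.
By Proposition \ref{prop:pairing}(2), $W_n$ contains a $\theta$-negative object $Q_n$ with coefficient at least $y$, where $y>0$ is independent of $n$ and $s$.

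We now use the pairing of Proposition \ref{prop:pairing}(3).
Since $J(P',P')=J(W_n,W_n)=0$, we have
\begin{gather*}
J(W_{n+1},P')\leq(1-s)J(W_n,P')\ ,\\
J(W_{n+1},W_n)\leq sJ(P',W_n)\leq2sJ(W_n,P')\leq2sJ(P,P')\ .
\end{gather*}
Choose $s$ with $2sJ(P,P')<y^2$.
By integrality, $J(Q_{n+1},Q_n)=0$ for all $n$, and $J(Q_n,P')=0$ for large $n$.

(2) Let $\alpha$ be the supremum of $-c_\theta(P)/\ell(P,\theta)$ over the $\theta$-negative objects, and define $\alpha'$ similarly.
Both are finite by Proposition \ref{prop:pairing}(2).
Choose a formal combination $F_0$ of two negative objects with $\ell_\theta(F_0)=\ell_{\theta'}(F_0)=1$ and $I(F_0,G)<-\max(\alpha,\alpha')$.
Theorem \ref{thm:sum} gives $W$ with $I(W,G)<-\max(\alpha,\alpha')$.
The terms of index $\theta$ contribute at least $-\alpha$, and those of index $\theta'$ at least $-\alpha'$.
So $W$ has a negative term of each index, and we conclude by Theorem \ref{thm:sum}(2).
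\end{proof}

\subsection{Tilting}

Let $\cH$ be a heart of $\Sigma$.
We call $P\in\cM_0$ \emph{projective} for $\cH$ if $\Hom(P,\cH[n])=0$ for $n\neq0$.
By Recollection \ref{rec:modules}(2), the indecomposable projectives are the objects $P_S$ dual to the simple objects $S$ of $\cH$.
Both tilts of $\cH$ at a simple object $S$ are again hearts of $\Sigma$: give $S$ the largest or the smallest phase, and rotate.
If $P$ is projective and $\Hom(P,S)=0$, then $P$ remains projective for these tilts.

The following argument is of a standard kind; compare \cite{AI12,HW}.

\begin{lemma}\label{lem:tilting}
Let $P$ be projective for $\cH$, let $Q\in\cM_0$ be presilting, and let $k\in\{0,1\}$.
Assume that $\Hom(P,Q[n])=0$ for $n>0$ and $\Hom(Q,P[n])=0$ for $n>k$.
Then a finite sequence of simple tilts, all keeping $P$ projective, leads to a heart $\cH_1$ with $\Hom(Q,\cH_1[n])=0$ for $n\notin[0,k]$.
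Moreover, $Q$ is projective for some heart of $\Sigma$ lying between $\cH_1$ and $\cH_1[1]$.
\end{lemma}

\begin{proof}
Let $n_0\leq n_1$ be the extreme integers $n$ with $\Hom(Q,\cH[n])\neq0$, and let $S$ be simple.
The filtration of Recollection \ref{rec:modules}(2) gives three facts.
If $\Hom(Q,S[n_0])\neq0$, there is a non-zero map $P_S[n_0]\to Q$.
If $\Hom(Q,S[n_1])\neq0$, there is a non-zero map $Q\to P_S[n_1]$.
If both hold, the composite $Q\to Q[n_1-n_0]$ is non-zero, so $n_0=n_1$.

Suppose that $n_0<0$.
As long as there is a simple object with $\Hom(Q,S[n_0])\neq0$, tilt so as to replace $S$ by $S[-1]$.
By the first fact, $P_S$ is not a summand of $P$, so $P$ stays projective.
Such an $S$ does not lie in $\cH[-1]$, so the hearts we obtain lie between $\cH[-1]$ and $\cH$.
As $\cH$ has finitely many torsion classes, the process stops, and $n_0$ has increased.
Repeating, we reach $n_0\geq0$.

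If now $n_1>k$, we lower $n_1$ in the same way, replacing simple objects $S$ with $\Hom(Q,S[n_1])\neq0$ by $S[1]$.
By the second fact, $P$ stays projective.
By the third, $\Hom(Q,S)=0$, so the condition $n_0\geq0$ is preserved.
For the last claim, if $n_1=1$, run this step once more, disregarding $P$.
\end{proof}

\section{The main result}\label{sec:main}

\subsection{The derivative of the mass}

Fix $E\in\Db(X)$ and a sheet $p$ at $b$.
We call $u\in\RR$ \emph{generic} if $b^u(v)\neq0$ for all heavy $v$.
This excludes a countable set.

\begin{lemma}\label{lem:truncation}
Let $u$ be generic.
For $\sigma\in p$ with $m_\sigma(E)\leq c$ and with central charge close enough to $b$, in terms of $c$ and $u$, the image of $E_{>u}\to E$ in $\Db(X)/\cL$ is independent of $\sigma$ and $c$ up to isomorphism over $E$.
\end{lemma}

\begin{proof}
A bound on the mass leaves finitely many classes for the heavy stable factors of $E$.
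Near $b$, none of them has phase $u$.
Under a small deformation, $E_{>u}$ then changes only by a part of the HN factor of phase $u$, which lies in $\cL$.
So the image is constant along paths of bounded mass which stay close to $b$.
By Lemma \ref{lem:limit}, the mass stays bounded when we move towards $b$ along a ray.
It also stays bounded when we rescale towards $b$ a fixed path joining two rays.
\end{proof}

For $w=(x,\tau)\in V_\CC^\perp\times\Sigma$ and small $t>0$, let $\sigma(tw)\in p$ be the point given by Proposition \ref{prop:local}(3).

\begin{proposition}\label{prop:derivative}
For generic $\theta$, there are a constant $m_p^\theta$, a real linear form $a^\theta$ and a continuous function $\mu^\theta$ on $\Sigma$ such that
\begin{equation}\label{eq:expansion}
m^\theta_{\sigma(tw)}(E)=m_p^\theta+t\big(a^\theta(x)+\mu^\theta(\tau)\big)
\end{equation}
for small $t$, locally uniformly in $w$ and in generic $\theta$.
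Moreover:
\begin{enumerate}\itemsep=0.1cm
\item For generic $\theta<\theta'<\theta+1$, there is $G\in\cF$ such that
\[
\mu^u(\tau)=\sum_SZ_\tau^u(S)\,I((P_S,u),G)\qquad\text{for }u\in\{\theta,\theta'\}\ ,
\]
where $S$ runs over the simple objects of the heart of $\tau$ at $u$.
\item For regular $\nu$, the quotients $(m^\nu_{\sigma(tw)}(E)-m_p^\nu(E))/t$ converge locally uniformly to $a^\nu(x)+\mu^\nu(\tau)$, where $a^\nu$ is linear and $\mu^\nu\coloneqq\int\mu^\theta d\nu(\theta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $m_\sigma^\theta(E)=Z^\theta(\xi)$, where
\[
\xi\coloneqq\sum_k(-1)^k\big([E_{>\theta+k}]-[E_{>\theta+k+1}]\big)\ .
\]
By Lemma \ref{lem:truncation}, the class of $\xi$ modulo $V$ is independent of $w$ for small $t$.
It gives the terms $m_p^\theta=b^\theta(\xi)$ and $a^\theta(x)=x^\theta(\xi)$.
It remains to compute $Z_\tau^\theta(\xi)$.

Lift $E$ to $\widetilde E\in\Db(Y)$, and let $h\coloneqq\RHom(-,\widetilde E)|_\cN\in\cM$.
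The restricted Yoneda functor induces a functor $\Db(X)/\cL\simeq\Db(Y)/\cN\to\cC$.
So the truncations $E_{>u}$ for $u\in\{\theta,\theta'\}+\ZZ$, taken at one point of a ray close to $b$, filter the image of $h$ in $\cC$.
We place each graded piece strictly between the two corresponding values of $u$.
This defines $G$.

Let $\cB$ be the lift of the heart at $\theta$ of $\sigma(tw)$.
The truncation triangles of $\widetilde E$ for $\cB$ satisfy, up to twist, the hypotheses of Proposition \ref{prop:pairing}(4).
Moreover, $\chi(P_S,-)$ is the coefficient of $S$ in the orthogonal projection onto $K_0(\cN)_\QQ$.
By the definition of $I$, the coefficient of $S$ in the projection of $\xi$ is therefore $I((P_S,\theta),G)$.
The same holds at $\theta'$.
This proves \eqref{eq:expansion} and (1).
The range of validity is locally uniform because only finitely many heavy classes occur.
The continuity of $\mu^\theta$ follows from \eqref{eq:expansion}.

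For (2), the functions $m^\theta$ are convex and uniformly bounded along a ray, and $a^\theta$ is bounded in $\theta$.
So we may integrate \eqref{eq:expansion}, by monotone convergence of the difference quotients.
The limit is finite by Lemma \ref{lem:limit}.
The convergence is locally uniform since the quotients are locally convex in $w$.
\end{proof}

\subsection{The descending directions}

We first treat measures supported at two points.

\begin{proposition}\label{prop:two}
For generic $\theta<\theta'<\theta+1$ and $a,a'>0$, the open set $\Omega\coloneqq\{a\mu^\theta+a'\mu^{\theta'}<0\}\subset\Sigma$ is empty or connected.
\end{proposition}

\begin{proof}
Let $G$ be as in Proposition \ref{prop:derivative}(1), and put $\Omega_u\coloneqq\{\mu^u<0\}$.
The points of $\Omega_\theta$ with a given heart $\cH$ at $\theta$ form a convex set $\Omega_\theta(\cH)$.
It is non-empty exactly when $\cH$ has a $\theta$-negative projective $P$.

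Suppose that $\cH'$ is obtained from $\cH$ by replacing a simple object $S$ by $S[-1]$, and that $P$ stays projective.
Choose $\tau\in\Omega_\theta(\cH)$ for which $S$ is the only simple object of phase $\theta+1$.
A small rotation of $\tau$ lies in $\Omega_\theta(\cH')$.
By Lemma \ref{lem:tilting} with $k=0$, any two hearts for which $P$ is projective are joined by such tilts and their inverses, and every presilting object of $\cM_0$ is projective for some heart.
Corollary \ref{coro:negative}(1) now shows that $\Omega_\theta$ is empty or connected.
The same holds for $\Omega_{\theta'}$.

Suppose that both are non-empty.
Corollary \ref{coro:negative}(2) and Lemma \ref{lem:tilting} with $k=1$ give a heart $\cH$ with a $\theta$-negative projective, and a heart $\cH'$ between $\cH$ and $\cH[1]$ with a $\theta'$-negative projective.
We may prescribe $Z^\theta$ and $Z^{\theta'}$ independently.
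If they are positive on the simple objects of $\cH$ and $\cH'$ respectively, they define a point of $\Sigma$ with these hearts at $\theta$ and $\theta'$.
Putting most of the weight on the negative projectives, we find a point of $\Omega_\theta\cap\Omega_{\theta'}\subset\Omega$.

Finally, multiplying $Z^{\theta'}$ by a positive constant while fixing $Z^\theta$ preserves both hearts.
A small constant moves any compact path of $\Omega_\theta$ into $\Omega$, and points of $\Omega\cap\Omega_\theta$ stay in $\Omega$ during the rescaling.
So $\Omega\cap\Omega_\theta$ is empty or connected, and likewise $\Omega\cap\Omega_{\theta'}$.
These two sets cover $\Omega$.
\end{proof}

\begin{theorem}\label{thm:descending}
For every object $E$, sheet $p$ and regular measure $\nu$, the set $\{\mu^\nu<0\}\subset\Sigma$ is empty or contractible.
\end{theorem}

\begin{remark}\label{rem:linear}
Let $U$ be a real vector space and $a$ a linear form on it.
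The theorem implies that $\{a(x)+\mu^\nu(\tau)<0\}\subset U\times\Sigma$ is empty or contractible.
Indeed, for $a\neq0$ this set is homeomorphic to the product of $\Sigma$ with a half-space.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:descending}]
We argue by induction on $\dim V$, the case $V=0$ being trivial.
Let $B$ be a small ball around $b$ in $b+V_\CC$, and $M$ the part of $p$ over $B$.
Writing central charges as $b+z$, put
\[
f^\nu\coloneqq m^\nu(E)-m_p^\nu(E)+K\|z\|^2\ .
\]
By Lemma \ref{lem:limit}, $f^\nu\geq-C\|z\|+K\|z\|^2$.
For large $K$, the set $\{f^\nu<0\}$ thus has relatively compact image in $B$.
By convexity along rays, it is homotopy equivalent to $\{\mu^\nu<0\}$.

We apply Proposition \ref{prop:morse} with $c_\infty=0$.
Condition (a) follows from \eqref{eq:minorant}, and (b) from Lemma \ref{lem:limit}.
Condition (c) is empty at $z=0$.
At a point $z\neq0$, the light classes span a proper subspace $V'\subset V$, which is orthogonal to $z$.
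So the derivative of $\|z\|^2$ vanishes on $V'_\CC$.
Condition (c) then follows from Propositions \ref{prop:local} and \ref{prop:derivative}(2), the induction hypothesis and Remark \ref{rem:linear}.

We conclude that every component of $\{f^\nu<0\}$ is contractible, and that:
\begin{itemize}
\item[$(*)$] for $c<0$, two points of $\{f^\nu<c\}$ which are connected in $\{f^\nu<0\}$ are connected in $\{f^\nu<c\}$.
\end{itemize}
It remains to connect two points $\tau,\tau'\in\{\mu^\nu<0\}$.

The integral of $(\mu^\theta(\tau),\mu^\theta(\tau'))$ lies in the open negative quadrant of $\RR^2$.
By Carath\'eodory's theorem for cones, so does a positive combination of its values at two generic points.
By Proposition \ref{prop:two}, the points $\tau$ and $\tau'$ are joined by a path on which some $a\mu^\theta+a'\mu^{\theta'}$ is negative.
Formula \eqref{eq:expansion} shows that $\mu^u$ tends to $\mu^\theta$ uniformly on this path as $u\to\theta$, and likewise at $\theta'$.
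So there is a regular measure $\nu_1$, concentrated near $\theta$ and $\theta'$, with $\mu^{\nu_1}<0$ on the path.

Put $\nu_s\coloneqq(1-s)\nu+s\nu_1$ for $s\in[0,1]$, and choose $K$ which works for all $s$.
Both $\tau$ and $\tau'$ lie in every $\{\mu^{\nu_s}<0\}$.
The set of $s$ for which they lie in the same component is open and contains $1$.
We show that it is closed.
After rescaling $\tau$ and $\tau'$, there is $\eta>0$ with $f^{\nu_s}<-\eta$ at both points for all $s$.
Let $s_n\to s$, with $s_n$ in our set.
By $(*)$, the two points are connected in $\{f^{\nu_{s_n}}<-\eta\}$.
On this set the mass of $E$ is bounded independently of $n$, so $f^{\nu_s}-f^{\nu_{s_n}}=O(|s-s_n|)$ there.
For large $n$, it is therefore contained in $\{f^{\nu_s}<0\}$.
\end{proof}

\subsection{Contractibility}

\begin{theorem}\label{thm:main}
Every connected component of $\Stab(X)$ is contractible, and is the universal cover of $\cP_0^+(X)$.
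\end{theorem}

\begin{proof}
Let $\DD\coloneqq\cP^+(X)/\mathrm{GL}_2^+(\RR)$ be the symmetric space of positive planes in $N(X)_\RR$.
It is a Hadamard manifold, in which the mirrors are totally geodesic and locally finite.
By Proposition \ref{prop:covering}, a component of $\Stab(X)$ is a principal $\widetilde{\mathrm{GL}}{}_2^+(\RR)$-bundle over a connected covering $M$ of the complement of the mirrors.
It is enough to show that $M$ is contractible.

Choose objects $E_j$ whose classes span $N(X)_\RR$, and put $E\coloneqq\bigoplus E_j$.
Let $f\colon M\to\RR$ be the mass $m(E)$, computed with a central charge whose real and imaginary parts are orthonormal.
We check the conditions of Proposition \ref{prop:morse} with $c_\infty=\infty$.

Since $f\geq\sum|Z(E_j)|$, sublevel sets have relatively compact image in $\DD$.
A unit speed geodesic of $\DD$ has an orthonormal frame $Z=Z_1+iZ_2$ with $Z_k''=\lambda_k^2Z_k$ and $\lambda_1^2+\lambda_2^2=1$; see \cite[Lemma 2.3]{FLL26}.
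Hence, where $Z(v)\neq0$,
\[
|Z(v)|''\geq\frac{\lambda_1^2Z_1(v)^2+\lambda_2^2Z_2(v)^2}{|Z(v)|}\ .
\]
Sum this over the HN factors of all the $E_j$.
Using \eqref{eq:minorant} and the Cauchy--Schwarz inequality, we get
\[
f''\geq\frac1f\sum_{k=1,2}\lambda_k^2\Big(\sum_j|Z_k(E_j)|\Big)^2\geq\frac\kappa f
\]
for a constant $\kappa>0$, because $Z_k$ has square $1$.
This proves (a).

Let $b\in\cP^+(X)$ be orthonormal.
Transporting $b$ along geodesics lifts a small ball of $\DD$ to $\cP^+(X)$.
The geodesics become curves $b+tw+O(t^2)$ with $w\in(\ker b)_\CC$, a space which contains $V_\CC$.
By Lemma \ref{lem:truncation}, no non-zero even shift preserves a sheet $p$ at $b$.
So the sheets of $M$ at $[b]$ are identified with the parts of the sheets $p$ lying over the lifted ball.
Their rays are parametrized, up to scaling, by $U\times\Sigma$, where $U\coloneqq(\ker b\cap V^\perp)_\CC$.

Condition (b) now follows from Lemma \ref{lem:limit}.
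By Proposition \ref{prop:derivative}(2), the initial derivative of $f$ along the ray $(x,\tau)$ is $a^\nu(x)+\mu^\nu(\tau)$, with $\nu=\frac\pi2d\theta$.
Condition (c) follows from Proposition \ref{prop:local}, Theorem \ref{thm:descending} and Remark \ref{rem:linear}.
\end{proof}

\section{Autoequivalences}\label{sec:aut}

In this section we realize the deck transformations by autoequivalences of $\Db(X)$.

\begin{theorem}\label{thm:aut}
The group $\Aut_0(X)$ acts simply transitively on the fibers of $\Stab(X)\to\cP_0^+(X)$.
Consequently it permutes the components transitively, and the stabilizer of a component is the fundamental group of the aspherical space $\cP_0^+(X)$.
\end{theorem}

\begin{proof}
Let $\sigma\in\Stab(X)$ have central charge $Z$.
We apply Sections \ref{sec:stab} and \ref{sec:main} to the smooth surface $Y$, at the point $Z\in\cP^+(Y)$.
For small $\epsilon$, the family $\sigma_\epsilon$ of Recollection \ref{rec:chou} lies in one sheet $p$.
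The light classes lie in the span of the exceptional curves, and the $\mathcal{O}_C(-1)$ are simple in $\cB$.
By Proposition \ref{prop:local}(2), the massless category of $p$ is therefore $\cK$.

Let $E\in\Db(Y)$.
By the convergence of the slicings, $m_{\sigma_\epsilon}(E)$ is bounded.
For the same reason, if $u\notin\ZZ$ is generic and $\epsilon$ is small, then $g_*$ sends the truncation $E_{>u}$ for $\sigma_\epsilon$ to that of $g_*E$ for $\sigma$.
By Lemma \ref{lem:truncation}, the sheet $p$ thus determines $\sigma$.

Let $\sigma'$ be another point over $Z$, with sheet $p'$.
By Recollection \ref{rec:smooth}, some $\Psi\in\Aut_0(Y)$ maps $p$ to $p'$.
It preserves their common massless category $\cK$, and the induced autoequivalence of $\Db(X)$ maps $\sigma$ to $\sigma'$.
This proves transitivity.

Suppose now that $\Psi\in\Aut_0(Y)$ preserves $\cK$ and that the induced autoequivalence fixes $\sigma$.
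The group generated by the twists by the $\mathcal{O}_C(-1)$ acts transitively on the bounded hearts of $\cK$; see \cite{HW} and \cite[Section 5.1]{Cho26}.
Choose $\beta$ in this group such that $\beta\Psi$ preserves $\cK^\heartsuit$.
On cohomology, $\beta$ acts by an element of the Weyl group which permutes the simple roots, hence trivially.
The functor $\beta$ induces the identity of $\Db(X)$, so $\beta\Psi$ preserves $\cB$ and fixes $\sigma_\epsilon$.
By Recollection \ref{rec:smooth}, $\beta\Psi$ is the identity.
Thus $\Psi$ induces the identity of $\Db(X)$.
The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{A Morse lemma for branched covers}\label{app:morse}

Let $B$ be a Hadamard manifold or an open Euclidean ball.
Let $B^\circ\subset B$ be the complement of a locally finite union of closed totally geodesic submanifolds of codimension two.
Let $M\to B^\circ$ be a covering, and $f\colon M\to\RR$ a continuous function which is bounded below.
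Sheets at $b\in B$ and their rays are defined as before, using small balls and geodesics.
Put $M_c\coloneqq\{f<c\}$.

\begin{proposition}\label{prop:morse}
Let $c_\infty\in\RR\cup\{\infty\}$, and assume the following.
\begin{itemize}\itemsep=0.1cm
\item[(a)] The function $f$ is convex along geodesics. For $c<c_\infty$, the set $M_c$ has relatively compact image in $B$, and on $M_c$ we have $f''\geq\kappa_c>0$ along unit speed geodesics.
\item[(b)] On each sheet $p$ at a point $b$, the function $f$ has the same limit $f(p)$ along all rays. For fixed $b$, the numbers $f(p)$ take finitely many values below any bound. For $c<c'$, there is a ball around $b$ over which $f\geq c$ on all sheets with $f(p)\geq c'$.
\item[(c)] If $b\notin B^\circ$ and $f(p)<c_\infty$, then $p$ is contractible, and the space of rays along which $f$ has negative initial derivative is empty or contractible.
\end{itemize}
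Then, for $c\leq c'\leq c_\infty$, every component of $M_{c'}$ is contractible, and $\pi_0(M_c)\to\pi_0(M_{c'})$ is injective.
\end{proposition}

\begin{proof}
Fix $c<c_\infty$.
We claim that every $b\in B$ has arbitrarily small balls such that, for all small $\epsilon>0$, each sheet $p$ over the ball satisfies one of the following:
\begin{enumerate}
\item $p\cap M_{c+\epsilon}$ is empty;
\item $p\cap M_c$ and $p\cap M_{c+\epsilon}$ are both contractible;
\item $p\cap M_{c+\epsilon}$ is a contractible component of $M_{c+\epsilon}$, disjoint from $M_c$.
\end{enumerate}
By (b), we can arrange (1) for all the sheets with $f(p)>c$ at once.
Suppose that $f(p)\leq c$ and $b\notin B^\circ$.
By convexity, $p\cap M_{c+\epsilon}$ meets each ray in a non-empty initial interval, so it is homotopy equivalent to $p$.
The same holds for $p\cap M_c$ if $f(p)<c$.
If $f(p)=c$, then $p\cap M_c$ is homotopy equivalent to the space of descending rays.
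So (2) holds, unless $f(p)=c$ and there is no descending ray.
In that case, (a) confines $p\cap M_{c+\epsilon}$ to a ball of radius $O(\sqrt\epsilon)$, uniformly in $p$, and (3) holds.
For $b\in B^\circ$ the same argument applies, the sets being convex.

Fix $k\geq2$ and $c_1\in(c,c_\infty)$.
Cover the closure of the image of $M_{c_1}$ by finite families $\mathcal U_k,\dots,\mathcal U_0$ of such balls.
We choose them so that the diameters in $\mathcal U_j$ are less than a third of a Lebesgue number of $\mathcal U_{j+1}$.
Take $\epsilon$ small enough for all these balls.
A component of $M_{c+\epsilon}$ which misses $M_c$ is of type (3), hence contractible.
Let $M'$ be the union of the other components.

Consider a map of pairs $(D^j,S^{j-1})\to(M',M_c)$ with $j\leq k$, and triangulate $D^j$ finely.
We deform the map into $M_c$, relative to the boundary, by induction on the skeleta, keeping the track of each $i$-simplex over a ball of $\mathcal U_i$.
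An $i$-simplex together with the track of its boundary lies in a single sheet over such a ball.
This sheet is of type (2), so the deformation extends over the simplex.
Hence the pair $(M',M_c)$ is $k$-connected.

Now consider the following property of $c'$: the groups $\pi_j(M_{c'})$ vanish for $1\leq j<k$, and $\pi_0(M_c)\to\pi_0(M_{c'})$ is injective for all $c\leq c'$.
It holds for very negative $c'$.
By compactness, it holds at $c'$ if it holds at all smaller values.
We have just shown that if it holds at $c'<c_\infty$, then it holds slightly beyond $c'$.
So it holds for all $c'\leq c_\infty$.
Since $k$ is arbitrary and $M_{c'}$ is a manifold, the result follows.
\end{proof}

\begin{thebibliography}{BPPW22}

\bibitem[AI12]{AI12} T.~Aihara and O.~Iyama, \emph{Silting mutation in triangulated categories}, J. Lond. Math. Soc. 85 (2012).

\bibitem[All13]{All13} D.~Allcock, \emph{Completions, branched covers, Artin groups and singularity theory}, Duke Math. J. 162 (2013).

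\bibitem[BB17]{BB17} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).

\bibitem[BD19]{BD19} C.~Brav and T.~Dyckerhoff, \emph{Relative Calabi--Yau structures}, Compos. Math. 155 (2019).

\bibitem[BM14]{BM14} A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).

\bibitem[BPPW22]{BPPW22} N.~Broomhead, D.~Pauksztello, D.~Ploog and J.~Woolf, \emph{Partial compactification of stability manifolds via massless semistable objects}, preprint (2022).

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[Cho26]{Cho26} T.-Y.~Chou, \emph{Stability manifolds and resolutions of singularities}, arXiv:2611.21297.

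\bibitem[Dav24]{Dav24} B.~Davison, \emph{Purity and 2-Calabi--Yau categories}, Invent. Math. 238 (2024).

\bibitem[Dri04]{Dri04} V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra 272 (2004).

\bibitem[FLL26]{FLL26} Y.-W.~Fan, T.-J.~Lee and C.~Li, \emph{Contractibility of stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.

\bibitem[FMR25]{FMR25} B.~Fantechi and R.~M.~Mir\'o-Roig, \emph{Lagrangian subspaces of the moduli space of simple sheaves on K3 surfaces} (2025).

\bibitem[HW]{HW} W.~Hara and M.~Wemyss, \emph{Spherical and semibrick classifications}, arXiv preprint (2022).

\bibitem[Ike21]{Ike21} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).

\bibitem[IY18]{IY18} O.~Iyama and D.~Yang, \emph{Silting reduction and Calabi--Yau reduction of triangulated categories}, Trans. Amer. Math. Soc. 370 (2018).

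\bibitem[KN13]{KN13} B.~Keller and P.~Nicol\'as, \emph{Weight structures and simple dg modules for positive dg algebras}, Int. Math. Res. Not. (2013).

\bibitem[Lan24]{Lan24} A.~Langer, \emph{Bridgeland stability conditions on normal surfaces}, Ann. Mat. Pura Appl. 203 (2024).

\bibitem[LM26]{LM26} E.~Lampetti and L.~Morstabilini, \emph{Shifted Lagrangian structures and syzygies on Calabi--Yau varieties}, arXiv preprint (2026).

\bibitem[Miz14]{Miz14} Y.~Mizuno, \emph{Classifying $\tau$-tilting modules over preprojective algebras of Dynkin type}, Math. Z. 277 (2014).

\bibitem[Ope26]{Ope26} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint (2026).

\bibitem[Ouc26]{Ouc26} G.~Ouchi, \emph{Connected components of spaces of stability conditions on twisted K3 surfaces}, arXiv:2612.44494.

\bibitem[PP26]{PP26} D.~Panov and A.~Petrunin, \emph{Braid spaces have no geodesic loops}, arXiv:2610.27437.

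\bibitem[QW18]{QW18} Y.~Qiu and J.~Woolf, \emph{Contractible stability spaces and faithful braid group actions}, Geom. Topol. 22 (2018).

\bibitem[Roc70]{Roc70} R.~T.~Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.

\bibitem[RV26]{RV26} A.-A.~Robotis and N.~Vilches, \emph{Degenerate complex structures on surfaces and stability conditions}, arXiv:2610.40035.

\end{thebibliography}

\end{document}
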